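\documentclass[10pt,a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prob}{Problem}
\renewcommand{\theprob}{\Alph{prob}}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\op}{\operatorname}
\newcommand{\wt}{\widetilde}

\title[Algebraic independence of automorphic forms]
{Algebraic independence of non-holomorphic automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

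\begin{document}

\begin{abstract}
We prove that the automorphic forms for an irreducible lattice in a semisimple Lie group $G$ satisfy no non-linear algebraic relations, apart from those of holomorphic origin. We assume that some simple factor of $G$ meets the minimal nilpotent orbit of its complexification, as every split or Hermitian factor does. For instance, automorphic forms on $SL(n,\R)$, $n\geq3$, are algebraically independent as soon as they are linearly independent modulo constants.

It follows that Maass cusp forms satisfy no algebraic differential equation beyond the Laplace equation, and that the non-constant members of a Laplace eigenbasis of any closed hyperbolic surface are algebraically independent. We also determine when the product of two automorphic forms is automorphic.
\end{abstract}

\maketitle

\section{Introduction}

This article is about polynomial identities among automorphic forms.

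Let us look first at the holomorphic case. Modular forms make up a ring, in which identities such as $E_4^2=E_8$ abound. Differentiation does not enlarge this ring by much. A non-constant modular function satisfies an algebraic differential equation of order three, and by theorems of Mahler \cite{Ma} and Nishioka \cite{Ni} it satisfies none of lower order. Bertrand and Zudilin \cite{BZ} showed similarly that Siegel modular forms of degree $n$ and their derivatives generate a field of transcendence degree $2n^2+n$.

Now let $\Gamma$ be a lattice in a semisimple Lie group $G$, and let $\A$ be the space of all automorphic forms on $\Gamma\backslash G$ in the sense of Harish-Chandra. Maass forms and real-analytic Eisenstein series are typical members. The space $\A$ is defined by linear conditions, which say nothing about products.

\begin{prob}\label{prob:a}
Find the algebraic relations among the elements of $\A$.
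\end{prob}

Since $\A$ is stable under differentiation, this includes the search for algebraic differential equations. To our knowledge the problem was open already for Maass forms on a closed hyperbolic surface. Its simplest instance is the following.

\begin{prob}\label{prob:b}
When is the product of two automorphic forms an automorphic form?
\end{prob}

We treat both problems for irreducible lattices, uniform or not and arithmetic or not, under one assumption on the Lie algebra $\g$ of $G$:
\begin{itemize}
\item[$(*)$] $\g$ has an ideal $\g'$ such that $\g'_\C$ is simple and the minimal nilpotent orbit of $\g'_\C$ meets $\g'$.
\end{itemize}
Every split or Hermitian simple ideal has this property; see Fact~\ref{list}.

The main result is Theorem~\ref{main}. It singles out a subspace $\A_0$ of $\A$, built from highest and lowest weight modules of $\g'$, such that
\begin{center}
\emph{forms that are linearly independent modulo $\A_0$ are algebraically independent over $\A_0$.}
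\end{center}
If $\g'$ is not of Hermitian type, then $\A_0=\C$ and Problem~\ref{prob:a} is solved completely: every relation follows from the linear ones (Corollary~\ref{nonherm}). If $\g'$ is of Hermitian type, the problem is reduced to $\A_0$, where the classical relations live. As for Problem~\ref{prob:b}, a product of two non-constant forms is never automorphic in the first case. For a simple group of Hermitian type and forms generating irreducible modules, it is automorphic exactly when both forms are nearly holomorphic or both are nearly antiholomorphic (Theorem~\ref{product}).

Groups that do not satisfy $(*)$ are beyond our method, and we leave both problems open for them. They include the complex groups and $SO_0(n,1)$ for $n\geq3$.

The closest earlier results are of three kinds.
\begin{itemize}
\item For a non-constant eigenfunction $\phi$ on a closed hyperbolic surface, Sarnak \cite{Sa} and Bernstein--Reznikov \cite{BR} bounded the spectral coefficients of $\phi^2$ from above. Reznikov \cite{Re} bounded them from below on average, and so showed that $\phi^2$ is not a finite sum of eigenfunctions. See \cite{GS,SS} for recent work on finite expansions of products. We show that no non-linear polynomial in independent non-constant eigenfunctions has a finite expansion, also in higher rank (Corollary~\ref{triple}).
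\item F\"urst, Hekkelman and Leimbach \cite{FHL} proved that the non-constant members of an eigenbasis are algebraically independent for a \emph{generic} metric on a closed manifold of dimension at least two. Their perturbation argument does not exhibit such a metric. Corollary~\ref{laplace} gives this property for \emph{every} closed hyperbolic surface and every closed ball quotient, among others.
\item Kobayashi and Oshima \cite[Theorem 6.1]{KO} proved that the tensor product of two infinite-dimensional irreducible $(\g,K)$-modules of a simple group is discretely decomposable only if both are highest weight modules or both are lowest weight modules. This is a local counterpart of Theorem~\ref{product}. It does not imply that theorem, because multiplication of functions might have a kernel.
\end{itemize}

As in \cite{KO}, we test a whole module along one direction, that of the highest non-compact root. This direction gives a raising operator $R$ and a lowering operator $L$, which are introduced in Section~\ref{sec:pre}. An automorphic form $u$ has a holomorphic continuation $\sum\tau^jL^ju/j!$ to the unit disc. Continuations of this sort go back to \cite{Sa,BR,KS}, and their growth is studied in \cite{KOp,Si}. In Section~\ref{sec:growth} we show that the continuation becomes \emph{more regular} at the boundary as the weight of $u$ increases. In a relation among forms of large weight the worst singularity therefore enters linearly, much as in Bony's paralinearization \cite{Bo}. Ergodicity prevents it from cancelling, as we see in Section~\ref{sec:boundary}. Section~\ref{sec:main} removes the restriction on weights by a counting argument from differential algebra. Problem~\ref{prob:b} is taken up in Section~\ref{sec:product}.

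\section{Preliminaries}\label{sec:pre}

Throughout, $G$ is a connected semisimple Lie group with finite center and no compact factors, $\Gamma$ is an irreducible lattice in $G$, and $\g'$ is an ideal as in $(*)$. Let $\theta$ be a Cartan involution, $\g=\kk+\p$ the Cartan decomposition, and $K$ the maximal compact subgroup with Lie algebra $\kk$. Put $\p'=\p\cap\g'$. A bar denotes conjugation of $\g_\C$ with respect to $\g$. The following list makes $(*)$ explicit.

\begin{fact}[{\cite[Corollary 5.9]{KO}, \cite{Ok}}]\label{list}
A non-compact real form of a complex simple Lie algebra meets the minimal nilpotent orbit unless it is isomorphic to
\[
\mathfrak{su}^*(2n),\quad \mathfrak{so}(n,1)\ (n\geq4),\quad \mathfrak{sp}(m,n),\quad \mathfrak f_{4(-20)},\quad\text{or}\quad \mathfrak e_{6(-26)}.
\]
\end{fact}

Choose an $\mathfrak{sl}_2$-triple $(H,E,F)$ in $\g'$ with $E$ in the minimal orbit. After conjugation we may assume $F=-\theta E$ (\cite[Chapter 9]{CM}).

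\begin{de}[raising and lowering operators]
We set
\[
h=i(F-E),\qquad R=\tfrac12\bigl(H+i(E+F)\bigr),\qquad L=\overline R .
\]
A vector $u$ in a $(\g,K)$-module has \emph{weight} $k$ if $hu=ku$.
\end{de}

Then $h\in i\kk$ and $R,L\in\p_\C$. We have $[h,R]=2R$, $[h,L]=-2L$, $[R,L]=h$ and $R+L=H$. Every $(\g,K)$-module is spanned by vectors of real weight. Let $\g_j=\kk_j+\p_j$ be the weight $j$ subspace of $\g_\C$. Because $R$ lies in the minimal orbit,
\begin{equation}\label{grading}
\g_\C=\g_{-2}+\g_{-1}+\g_0+\g_1+\g_2,\qquad \g_2=\C R,\quad \g_{-2}=\C L .
\end{equation}
Let $B$ be the multiple of the Killing form with $B(R,L)=1$, so that $B(h,h)=2$. We give $\g_\C$ the Hermitian inner product $-B(Y,\theta\overline Z)$. The spaces $\g_j$ are mutually orthogonal, and $R$, $L$ are unit vectors. Put
\[
a_t=\exp tH,\qquad e_\vartheta=\exp(i\vartheta h)\in K .
\]

Let $\OO$ be the algebra of right $K$-finite real-analytic functions on $G$. It is an integral domain, and $\g_\C$ acts on it by derivations through right translation. Write $\|g\|$ for the operator norm of $\op{Ad}(g)$. An \emph{automorphic form} is a smooth function on $\Gamma\backslash G$ that is right $K$-finite, is finite under the center $Z(\g_\C)$ of $U(\g_\C)$, and is $O(\|g\|^d)$ for some $d$. The automorphic forms make up a $(\g,K)$-submodule $\A$ of $\OO$.

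\begin{de}\label{def:O}
We set
\begin{align*}
\OO_+&=\{\varphi\in\OO: L^m\varphi=0\text{ for some }m\},\\
\OO_-&=\{\varphi\in\OO: R^m\varphi=0\text{ for some }m\},\\
\OO_0&=\{\varphi\in\OO: R^m\varphi\in\OO_+\text{ for some }m\},
\end{align*}
and $\A_\pm=\A\cap\OO_\pm$, $\A_0=\A\cap\OO_0$. Let $\B$ be the subalgebra of $\OO$ generated by $\OO_0$.
\end{de}

All these spaces are $(\g,K)$-submodules, because $\op{ad}R$ and $\op{ad}L$ are nilpotent and $K$ is connected. The spaces $\OO_\pm$ are subalgebras of $\OO$, and $\OO_0$ contains both.

We shall use Moore's theorem: every non-compact closed subgroup of $G$ acts ergodically on $\Gamma\backslash G$ (\cite[Theorem 2.2.6]{Zi}). Recall also that $\p'_\C$ is an irreducible $K$-module unless $\g'$ is of Hermitian type. In the Hermitian case it is the sum of two irreducible abelian submodules $\p_\pm$. The center of $\kk$ preserves the line $\g_2$, so we can label them so that $R\in\p_+$ and $L\in\p_-$.

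\begin{lem}\label{A0}
\begin{enumerate}
\item If $\g'$ is not of Hermitian type, then $\A_0=\C$.
\item If $\g'$ is of Hermitian type, then $\A_\pm$ consists of the forms annihilated by a power of $\p_\mp$, and $\p_+$ acts locally nilpotently on $\A_0/\A_+$.
\item In either case $\A_+\cap\A_-=\C$, and every irreducible submodule of $\A_0$ lies in $\A_+$ or in $\A_-$.
\end{enumerate}
\end{lem}

For simple $G$ of Hermitian type, $\A_+$ and $\A_-$ are thus the spaces of \emph{nearly holomorphic} and \emph{nearly antiholomorphic} forms.

\begin{proof}
We make three observations.

First, $f\in\A$ is constant if $U(\g'_\C)f$ is finite-dimensional. Indeed, $E$ is then nilpotent on $f$, so $t\mapsto f(x\exp tE)$ is a polynomial. By Poincar\'e recurrence it is constant for almost all $x$, and Moore's theorem applies.

Second, if $Y\in\g_\C$ is locally nilpotent on a $(\g,K)$-module, then so are its $K$-conjugates.

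Third, if $\p'_\C$ is spanned by elements that are locally nilpotent on a $(\g,K)$-module, then $\g'$ acts locally finitely on it, by the Poincar\'e--Birkhoff--Witt theorem.

In case (1), the $K$-conjugates of $L$ span $\p'_\C$, whence $\A_+=\C$. The same holds for $R$, so $\g'$ acts locally finitely on $\A_0/\C$, and therefore on $\A_0$. Thus $\A_0=\C$. In case (2), the conjugates of $R$ and $L$ span the abelian algebras $\p_+$ and $\p_-$. This gives (2) and also $\A_+\cap\A_-=\C$. Finally, an irreducible submodule of $\A_0$ that is not contained in $\A_+$ meets $\A_+$ trivially, so $R$ is locally nilpotent on it.
\end{proof}

Define $\rho(g)=\inf_{\gamma\in\Gamma}\|\gamma g\|\geq1$. Since $\rho(gg')\leq\rho(g)\|g'\|$, this is a continuous function on $\Gamma\backslash G$. We call $g\in G$ \emph{generic} if $\log\rho(ga_t)=o(t)$ as $t\to+\infty$, and every point of $\Gamma\backslash G$ is the limit of $\Gamma ga_{t_n}$ for some sequence $t_n\to+\infty$.

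\begin{lem}\label{generic}
Almost every $g\in G$ is generic.
\end{lem}

\begin{proof}
The second condition follows from the ergodicity of $a_t$. Birkhoff's theorem, applied to the bounded function $\log\rho(xa_1)-\log\rho(x)$, shows that $n^{-1}\log\rho(xa_n)$ converges for almost all $x$. The limit is $0$ by recurrence.
\end{proof}

\section{Growth of Raising Operators}\label{sec:growth}

In this section and the next, $X$ is a finitely generated $(\g,K)$-submodule of $\A$. We rely on the following standard results.

\begin{fact}\label{CW}
\begin{enumerate}
\item \textup{(Harish-Chandra; see \cite[\S1]{BJ})} The module $X$ is admissible, and there is a single $d$ such that every element of $X$ is $O(\|g\|^d)$.
\item \textup{(Casselman; see \cite[\S4.2]{Wa})} The module $X$ embeds in the representation smoothly induced from a finite-dimensional representation $W$ of a minimal parabolic subgroup.
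\item \textup{(Casselman--Wallach; see \cite[Chapter 11]{Wa}, \cite{BK})} If two smooth Fr\'echet representations of moderate growth both have $X$ as their space of $K$-finite vectors, then the identity of $X$ extends to a topological isomorphism between them.
\end{enumerate}
\end{fact}

Given an inner product on $X$, we write $\|\nabla_\p v\|^2=\sum\|Yv\|^2$, where $Y$ runs over an orthonormal basis of $\p_\C$. The sum does not depend on the basis. We define $\|\nabla_\kk v\|$ in the same way. Let $\Delta_K=-\sum Y^2$, summed over an orthonormal basis of $\kk$. For a $K$-invariant inner product, $\|\nabla_\kk v\|^2=\langle\Delta_Kv,v\rangle$.

The module $X$ need not be unitarizable, but the following substitute is enough.

\begin{lem}\label{norm}
There are a $K$-invariant inner product on $X$ and constants $\kappa,r,C\geq0$ such that, for $v,w\in X$, $g\in G$ and unit vectors $Y\in\g_\C$,
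\begin{gather}
|\langle Yv,w\rangle+\langle v,\overline Yw\rangle|\leq\kappa\|v\|\,\|w\|,\label{skew}\\
\|\nabla_\p v\|\leq\|\nabla_\kk v\|+\kappa\|v\|,\label{pk}\\
|v(g)|\leq C\rho(g)^d\,\|(1+\Delta_K)^rv\|.\label{sob}
\end{gather}
\end{lem}

\begin{proof}
Let $P_0$ be a minimal parabolic subgroup, with Lie algebra $\mathfrak m+\mathfrak a+\mathfrak n$ and $\mathfrak a\subset\p$. By Fact~\ref{CW}~(2) we can realize $X$ in the space of smooth $\varphi:G\to W$ with $\varphi(gp)=p^{-1}\varphi(g)$ for $p\in P_0$. Take the inner product of $L^2(K,W)$. An element of $\g$ acts on $\varphi|_K$ as a real vector field plus a smooth matrix-valued function. Integration by parts gives \eqref{skew}.

Write $\partial_Y$ for right differentiation. For $y\in K$ we have $(Y\varphi)(y)=-(\partial_{\op{Ad}(y)^{-1}Y}\varphi)(y)$. Hence $\|\nabla_\p\varphi\|$ and $\|\nabla_\kk\varphi\|$ may be computed with $\partial_Y$ in place of $Y$. Let $\{Z_i\}$ be an orthonormal basis of $\mathfrak n$. An orthonormal basis of $\p$ consists of one of $\mathfrak a$ together with the vectors
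\[
\frac{Z_i-\theta Z_i}{\sqrt2}=\sqrt2\,Z_i-\frac{Z_i+\theta Z_i}{\sqrt2}.
\]
The vectors $(Z_i+\theta Z_i)/\sqrt2$ are orthonormal in $\kk$. For $Z\in\mathfrak a+\mathfrak n$, the operator $\partial_Z$ acts on $\varphi$ by a fixed endomorphism of $W$. Now \eqref{pk} follows from the triangle inequality.

Finally, consider two closures of $X$. One is taken in the smooth induced representation, whose topology is given by the norms $\|(1+\Delta_K)^r\,\cdot\,\|$. The other is taken in the Fr\'echet space of smooth functions on $G$ all of whose right derivatives are $O(\|g\|^d)$. They are isomorphic by Fact~\ref{CW}~(3). This gives \eqref{sob} with $\|g\|$ in place of $\rho(g)$, and $\Gamma$-invariance gives \eqref{sob} itself.
\end{proof}

Our goal is the next estimate. It is essential that $c$ does not depend on $u$. The symbol $C_u$ stands for constants that may depend on $u$ but not on $j$ or $g$.

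\begin{prop}\label{growth}
There is a constant $c\geq0$ such that, for all $u\in X$ of weight $k$, all $j\geq0$ and all $g\in G$,
\begin{align*}
|(R^ju)(g)|&\leq C_u\,j!\,(1+j)^{c+k/2}\rho(g)^d,\\
|(L^ju)(g)|&\leq C_u\,j!\,(1+j)^{c-k/2}\rho(g)^d.
\end{align*}
\end{prop}

Put $\nu_j(u)=\|R^ju\|^2/(j!)^2$. We first derive a recursive inequality. It uses the fact that the $K$-types of the vectors $R^ju$ lie on finitely many parallel half-lines, the pencils of Vogan \cite{Vo}.

\begin{lem}\label{recursion}
There is a constant $\sigma$ with the following property. Let $u\in X$ be a non-zero weight vector, and let $k^*$ be the largest weight in $U(\kk_\C)u$. Then for $j\geq1$ and every $b\in\p_1$ of norm at most $1$,
\begin{equation}\label{rec}
\nu_{j+1}(u)+\frac{\nu_j(bu)}{2(j+1)^2}\leq\Bigl(1+\frac{k^*+\sigma}{j}+\frac{C_u}{j^2}\Bigr)\nu_j(u).
\end{equation}
\end{lem}

\begin{proof}
Take a Cartan subalgebra $\mathfrak t$ of $\kk$ containing $ih$. Choose a positive system for $\kk_\C$ containing the roots that are positive on $h$, and let $\rho_\kk$ be its half sum. By \eqref{grading}, $[\kk_1,R]=0$. For $Z\in\kk_0$ we have
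\[
[Z,R]=B([Z,R],L)R=B(Z,h)R.
\]
So $R$ is a highest weight vector for $K$, of $\mathfrak t$-weight $\beta=B(h,\cdot)$. Note that $(\beta,\mu)=\mu(h)$ for every $\mu$, and $(\beta,\beta)=2$.

Put $w=R^ju$. It is the image of $R^{\otimes j}\otimes u$ under a $K$-map $\p_\C^{\otimes j}\otimes U(\kk_\C)u\to X$. The vector $R^{\otimes j}$ generates an irreducible $K$-module of highest weight $j\beta$. Hence each $K$-type in $w$ has highest weight $j\beta+\mu$, where $\mu$ is one of the finitely many $\mathfrak t$-weights of $U(\kk_\C)u$. On this $K$-type $\Delta_K$ acts by $(j\beta+\mu,\,j\beta+\mu+2\rho_\kk)$. Since $\mu(h)\leq k^*$, we obtain
\begin{equation}\label{casimir}
\|\nabla_\kk w\|^2\leq\bigl(2j^2+2(k^*+\rho_\kk(h))j+C_u\bigr)\|w\|^2 .
\end{equation}

Let $k$ be the weight of $u$. As $R$, $L$, $b$ are orthogonal,
\[
\|Rw\|^2+\|Lw\|^2+\|bw\|^2\leq\|\nabla_\p w\|^2 .
\]
From $(RL-LR)w=(k+2j)w$ and \eqref{skew} we get
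\[
\|Rw\|^2-\|Lw\|^2\leq(k+2j)\|w\|^2+2\kappa\|\nabla_\p w\|\,\|w\| .
\]
Add these two inequalities, and use \eqref{pk} and \eqref{casimir}:
\begin{align*}
2\|Rw\|^2+\|bw\|^2
&\leq\bigl(\|\nabla_\kk w\|+2\kappa\|w\|\bigr)^2+(k+2j)\|w\|^2\\
&\leq\bigl(2j^2+2(k^*+\rho_\kk(h)+1+2\sqrt2\kappa)j+C_u\bigr)\|w\|^2 .
\end{align*}
Since $[b,R]=0$, we have $bw=R^jbu$. Division by $2((j+1)!)^2$ gives \eqref{rec} with $\sigma=\rho_\kk(h)-1+2\sqrt2\kappa$.
\end{proof}

The next lemma replaces $k^*$ by the weight of $u$ itself.

\begin{lem}\label{good}
If $u\in X$ has weight $k$, then $\nu_j(u)=O(j^{k+\sigma})$ as $j\to\infty$.
\end{lem}

\begin{proof}
Call a weight vector \emph{good} if it satisfies the conclusion. The good vectors of a given weight form a vector space.

(a) \emph{If $\kk_1u=0$, then $u$ is good.} In this case $U(\kk_\C)u=U(\kk_{-1})U(\kk_0)u$, so $k^*=k$. Iterate \eqref{rec} with $b=0$.

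(b) \emph{If $Ru$ is good, then so is $u$.} This follows from $\nu_j(Ru)=(j+1)^2\nu_{j+1}(u)$.

(c) \emph{If $u$ is good and $b\in\p_1$, then $bu$ is good.} We may assume that $b$ has norm at most $1$. Summing \eqref{rec} over $J\leq j<2J$ gives
\[
\sum_{J\leq j<2J}\frac{\nu_j(bu)}{2(j+1)^2}\leq\nu_J(u)+\frac{C_u}{J}\sum_{J\leq j<2J}\nu_j(u)=O(J^{k+\sigma}).
\]
Hence $\min_{J\leq j<2J}\nu_j(bu)=O(J^{k+1+\sigma})$. On the other hand, \eqref{rec} for the vector $bu$ gives $\nu_{j+1}(bu)\leq(1+C_{bu}/j)\nu_j(bu)$. So $\nu_{2J}(bu)$ and $\nu_{2J+1}(bu)$ are at most a constant times this minimum. As $bu$ has weight $k+1$, it is good.

The bracket $\g_1\times\g_1\to\C R$ is non-degenerate, because $B([Y,Z],L)=B(Y,[Z,L])$ and $\op{ad}L:\g_1\to\g_{-1}$ is bijective. Since $\kk_2=0$, both $\kk_1$ and $\p_1$ are abelian. We can therefore choose bases $\{Y_i\}$ of $\kk_1$ and $\{b_i\}$ of $\p_1$ with $[Y_i,b_l]=\delta_{il}R$. All these elements commute with $R$.

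Let $X^{(n)}$ be the space of vectors annihilated by all monomials $Y^\alpha$ of degree $n$. By $K$-finiteness, $X=\bigcup_nX^{(n)}$. We show by induction on $n$ that the weight vectors in $X^{(n)}$ are good. The case $n=1$ is (a). Let $u\in X^{(n+1)}$ have weight $k$, where $n\geq1$, and put
\[
u'=nRu-\sum_ib_iY_iu .
\]
For $|\alpha|=n$ we have
\[
Y^\alpha\sum_ib_iY_iu=\sum_ib_iY^\alpha Y_iu+\sum_i\alpha_iRY^\alpha u=nRY^\alpha u .
\]
Thus $u'\in X^{(n)}$. Also $Y_iu\in X^{(n)}$. By the induction hypothesis and (c), the vectors $u'$ and $b_iY_iu$ are good, of weight $k+2$. So $Ru$ is good, and $u$ is good by (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{growth}]
Let $U_l$ be the standard filtration of $U(\g_\C)$. The $\mathfrak t$-weights in $U_lu$ have norm at most $C_u(1+l)$. Hence
\begin{equation}\label{freq}
\Delta_K\leq C_u(1+l)^2\quad\text{on the $K$-module generated by }U_lu .
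\end{equation}
The first inequality now follows from \eqref{sob} and Lemma~\ref{good}, for any $c\geq2r+\sigma/2$. For the second, replace $(H,E,F)$ by $(H,-E,-F)$. This changes $(h,R,L)$ into $(-h,L,R)$.
\end{proof}

\section{Boundary Behavior}\label{sec:boundary}

For $\varphi\in\OO$ and $g\in G$, consider the power series
\[
\wt\varphi(g;\tau)=\sum_{j\geq0}\frac{\tau^j}{j!}(L^j\varphi)(g).
\]
The map $\varphi\mapsto\wt\varphi(g;\cdot)$ is a ring homomorphism which turns $L$ into $d/d\tau$. It sends $\OO_+$ to polynomials. By Proposition~\ref{growth}, it sends $X$ to holomorphic functions on the unit disc.

Set $k_0=2c+4$. If $u\in X$ has weight at least $k_0$, the series $\wt u(g;\tau)$ converges absolutely for $|\tau|\leq1$, locally uniformly in $g$. Similarly, for $v\in X$ and $|\tau|<1$ put
\[
\Psi_v(g;\tau)=\sum_{j\geq0}\frac{(-\tau)^j}{j!}(R^jv)(g).
\]
If $v$ has weight at most $-k_0$, then $\Psi_v$ is continuous on $(\Gamma\backslash G)\times[0,1]$, and there
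\begin{equation}\label{Psi}
|\Psi_v(g;\tau)|\leq C_v\,\rho(g)^d .
\end{equation}

\begin{lem}\label{unique}
Let $\varphi\in\OO$ be a weight vector. If the series $\wt\varphi(g;1)$ converges absolutely to $0$ for every $g$, then $\varphi=0$. The same holds for the series $\Psi_v(g;1)$ of a weight vector $v\in X$.
\end{lem}

\begin{proof}
If $\varphi$ has weight $k$, then $\wt\varphi(ge_\vartheta;1)=e^{ik\vartheta}\sum_je^{-2ij\vartheta}(L^j\varphi)(g)/j!$. This vanishes for all $\vartheta$, so its first Fourier coefficient $\varphi(g)$ is zero. The proof for $\Psi_v$ is the same.
\end{proof}

The two series are linked through the flow $a_t$. From now on we write
\[
\tau=\tanh t,\qquad \delta=1-\tau^2=(\cosh t)^{-2}.
\]

\begin{lem}\label{flow}
If $u\in X$ has weight $k$, then $\wt u(g;\tau)=\delta^{k/2}\,\Psi_u(ga_t;\tau)$ for all $t\in\R$.
\end{lem}

\begin{proof}
In $SL(2,\C)$, with $(h,R,L)$ as the standard triple, we have
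\[
\exp(\tau L)=\exp\bigl(t(R+L)\bigr)\exp(-\tau R)\,(\cosh t)^{-h}.
\]
Since $u$ is real-analytic, this proves the lemma for small $t$. The left side is analytic in $t\in\R$, so it remains to see that the right side is.

By \eqref{pk} and \eqref{freq}, $\|Hv\|\leq C_u(1+l)\|v\|$ for $v\in U_lu$. Therefore
\[
\|H^nR^ju\|\leq C_u^{\,n}\,\frac{(j+n)!}{j!}\,\|R^ju\|.
\]
By \eqref{sob} and Lemma~\ref{good}, the series $\sum_{n,j}s^nz^j(H^nR^ju)(g)/(n!\,j!)$ converges absolutely when $C_u|s|+|z|<1$, for every $g$. For real $s$ its sum is $\Psi_u(ga_s;-z)$. Applying this at every point $ga_t$, we see that $(t,z)\mapsto\Psi_u(ga_t;z)$ is analytic on $\R\times(-1,1)$.
\end{proof}

\begin{lem}\label{deriv}
Let $g$ be generic and let $u\in X$ have weight $k$. For every $l\geq0$ and $\varepsilon>0$, the $l$-th derivative in $\tau$ satisfies
\[
\wt u^{(l)}(g;\tau)=O\bigl(\delta^{\min(0,\,k/2-l)-\varepsilon}\bigr)\qquad(0\leq\tau<1).
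\]
\end{lem}

\begin{proof}
Lemma~\ref{flow} for $L^lu$ reads
\begin{equation}\label{high}
\wt u^{(l)}(g;\tau)=\delta^{k/2-l}\,\Psi_{L^lu}(ga_t;\tau).
\end{equation}
Since $g$ is generic, $\rho(ga_t)^d=O(\delta^{-\varepsilon})$. So \eqref{Psi} gives the claim whenever $k-2l\leq-k_0$. The remaining cases follow by integrating in $\tau$, because $\delta$ is comparable to $1-\tau$.
\end{proof}

We can now rule out linear relations, and all relations among forms of large weight.

\begin{prop}\label{key}
Let $u_1,\dots,u_n\in X$ be linearly independent modulo $\A_+$, and let $u_i$ have weight $k_i$. Let $P\in\OO_+[x_1,\dots,x_n]$ satisfy $P(u_1,\dots,u_n)=0$. Then $P=0$ in each of the following cases:
\begin{enumerate}
\item $\deg P\leq1$;
\item $k_i\geq k_0$ for all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $P\neq0$. We may take $P$ to be a non-zero relation of least degree. Give $x_i$ the weight $k_i$. The weight components of $P$ are again relations, so we may assume that $P$ is homogeneous for the weight. Clearly $\deg P\geq1$. Discard the variables that do not occur in $P$, and put
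\[
k=\min_ik_i,\qquad q_i=\frac{\partial P}{\partial x_i}(u_1,\dots,u_n).
\]
Each $q_i$ is a weight vector, and $q_i\neq0$ by minimality. In case (1), $q_i\in\OO_+$. In case (2), $q_i$ is a polynomial over $\OO_+$ in vectors of $X$ of weight at least $k_0$. In both cases $\wt q_i(g;\tau)$ converges absolutely for $|\tau|\leq1$ and is continuous in $(g,\tau)$.

Fix a generic $g$, and an integer $m\geq1$ with $k_i-2m\leq-k_0$ for all $i$. Apply $\varphi\mapsto\wt\varphi(g;\tau)$ to the relation and differentiate $m$ times. Leibniz's rule gives
\begin{equation}\label{leibniz}
\sum_i\wt q_i(g;\tau)\,\wt u_i^{(m)}(g;\tau)+S(\tau)=0 .
\end{equation}
Here $S$ is a finite sum of terms
\[
(\text{polynomial in }\tau)\cdot\wt u_{i_1}^{(l_1)}\cdots\wt u_{i_p}^{(l_p)},
\qquad l_1+\dots+l_p\leq m,\quad l_1,\dots,l_p\leq m-1,
\]
with $0\leq p\leq\deg P$. By Lemma~\ref{deriv} such a term is $O(\delta^{e-\varepsilon})$, where $e=\sum_s\min(0,k/2-l_s)$. We claim that
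\[
e\geq k/2-m+1 .
\]
If no $l_s$ exceeds $k/2$, then $e=0$ and the claim follows from the choice of $m$. If exactly one does, it follows from $l_s\leq m-1$. If at least two do, we are in case (2). Then $k\geq4$ and $e\geq k-m$, so the claim holds again. Thus $S(\tau)=o(\delta^{k/2-m})$ as $\tau\to1$.

By Lemma~\ref{deriv}, the summands in \eqref{leibniz} with $k_i>k$ are also $o(\delta^{k/2-m})$. Divide \eqref{leibniz} by $\delta^{k/2-m}$ and use \eqref{high}. We obtain
\[
\lim_{t\to+\infty}\ \sum_{i:\,k_i=k}\wt q_i(g;\tau)\,\Psi_{L^mu_i}(ga_t;\tau)=0 .
\]
Given $y\in\Gamma\backslash G$, let $t\to+\infty$ along a sequence for which $\Gamma ga_t\to y$. Since $g$ is fixed, the coefficients tend to $\wt q_i(g;1)$, whatever $y$ is. Hence $\Psi_v(y;1)=0$ for all $y$, where
\[
v=L^m\sum_{i:\,k_i=k}\wt q_i(g;1)\,u_i\in X .
\]
Lemma~\ref{unique} gives $v=0$. As the $u_i$ are independent modulo $\A_+$, we get $\wt q_i(g;1)=0$ whenever $k_i=k$.

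This holds for all generic $g$, and so for all $g$ by Lemma~\ref{generic} and continuity. Lemma~\ref{unique} now gives $q_i=0$ for these $i$, a contradiction.
\end{proof}

\section{Algebraic Independence}\label{sec:main}

Recall from Definition~\ref{def:O} that the algebra $\B$ contains $\A_0$. It also contains the matrix coefficients of all finite-dimensional representations of $G$.

\begin{thm}[algebraic independence]\label{main}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors, satisfying $(*)$. Let $\Gamma$ be an irreducible lattice in $G$. For automorphic forms $f_1,\dots,f_p$ on $\Gamma\backslash G$, the following are equivalent:
\begin{enumerate}
\item[(i)] $f_1,\dots,f_p$ are linearly independent over $\C$ modulo $\A_0$;
\item[(ii)] $f_1,\dots,f_p$ are algebraically independent over $\B$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (ii) implies (i). Assume that (i) holds and (ii) fails. We shall count transcendence degrees by the method of leaders and separants (see \cite{Ko}).

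Let $X$ be the $(\g,K)$-module generated by the $f_i$. By the definition of $\A_0$, the operator $R$ is injective on $X/(X\cap\A_0)$. The weight components of the $f_i$ generate a finitely generated graded $\C[R]$-submodule of this quotient. Being torsion-free, it has a homogeneous basis. Lift the basis to weight vectors $v_1,\dots,v_n\in X$, and put $v_{a,j}=R^jv_a$. Then the $v_{a,j}$ ($1\leq a\leq n$, $j\geq0$) are linearly independent modulo $\A_0$.

Modulo $\A_0\subset\B$, the $f_i$ are linearly independent linear combinations of the $v_{a,j}$. Since (ii) fails, the $v_{a,j}$ are algebraically dependent over $\B$. Choose a non-zero relation $Q\in\B[x_{a,j}]$ of least degree.

We work in the fraction field of $\OO$. Let $\F_+$ be the fraction field of $\OO_+$. The coefficients of $Q$ are polynomials in finitely many $\varphi_1,\dots,\varphi_s\in\OO_0$. Let $\F$ be the field generated over $\F_+$ by all $R^j\varphi_i$. It is stable under $R$. Since $R^j\varphi_i\in\OO_+$ for large $j$, it has finite transcendence degree $D$ over $\F_+$.

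Order the variables $x_{a,j}$ first by $j$ and then by $a$. Let $x_{a_0,j_0}$ be the largest one in $Q$. By minimality, $\partial Q/\partial x_{a_0,j_0}$ has a non-zero value $q$ at $(v_{a,j})$. Applying $R^l$ to the relation, for $l\geq1$, we get
\[
q\,v_{a_0,j_0+l}=\text{a polynomial over $\F$ in the $v_{a,j}$ that precede }v_{a_0,j_0+l}.
\]
So for every $J\geq j_0$ the field $\F(v_{a,j}:j\leq J)$ is generated over $\F$ by those $v_{a,j}$, $j\leq J$, with $a\neq a_0$ or $j\leq j_0$. Its transcendence degree over $\F_+$ is therefore at most
\[
(n-1)(J+1)+j_0+1+D .
\]

On the other hand, choose $j_1$ such that $v_{a,j}$ has weight at least $k_0$ for all $a$ and all $j\geq j_1$. By Proposition~\ref{key}~(2), the $v_{a,j}$ with $j_1\leq j\leq J$ are algebraically independent over $\F_+$. There are $n(J-j_1+1)$ of them, which is a contradiction for large $J$.
\end{proof}

With Lemma~\ref{A0}~(1) we obtain the complete answer to Problem~\ref{prob:a} in the non-Hermitian case.

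\begin{cor}\label{nonherm}
Suppose that $\g'$ is not of Hermitian type; for example, let $G=SL(n,\R)$ with $n\geq3$. If the automorphic forms $1,f_1,\dots,f_p$ are linearly independent, then $f_1,\dots,f_p$ are algebraically independent.
\end{cor}

For functions on a closed locally symmetric space, the Hermitian case is no exception.

\begin{cor}[Laplace eigenfunctions]\label{laplace}
In the setting of Theorem~\ref{main}, suppose that $M=\Gamma\backslash G/K$ is compact. Then any linearly independent Laplace eigenfunctions on $M$ with non-zero eigenvalues are algebraically independent.
\end{cor}

This covers all closed hyperbolic surfaces and closed complex hyperbolic manifolds, after passage to a double cover if necessary.

\begin{proof}
The eigenspaces are finite-dimensional and stable under $Z(\g_\C)$, so they lie in $\A$. The given eigenfunctions are orthogonal to the constants. It is therefore enough to show that a $K$-invariant $f\in\A_0$ is constant.

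As $\Gamma\backslash G$ is compact, $\A$ is a sum of irreducible unitary modules. So $\A_0=\A_++\A_-$ by Lemma~\ref{A0}~(3). By averaging over $K$ and by complex conjugation, we may assume $f\in\A_+$. In the norm of $L^2(\Gamma\backslash G)$, a vector $v$ of weight $k$ satisfies
\[
\|Lv\|^2=\|Rv\|^2-k\|v\|^2 .
\]
Thus $L$ is injective in negative weights, and $L^mf=0$ forces $Lf=0$. The same identity then gives $Rf=0$. Hence $f\in\A_+\cap\A_-=\C$.
\end{proof}

In the classical case, the contrast with the theorems of Mahler and Nishioka takes the following form.

\begin{cor}[Maass forms]\label{maass}
Let $\Gamma$ be a lattice in $SL(2,\R)$. Let $\phi_1,\dots,\phi_p$ be linearly independent $\Gamma$-invariant functions of moderate growth on the upper half-plane, with
\[
-y^2(\partial_x^2+\partial_y^2)\phi_i=s_i(1-s_i)\phi_i,\qquad s_i\in\C\setminus\mathbb Z .
\]
Then the functions
\[
\phi_i,\qquad\partial_z^j\phi_i,\qquad\partial_{\bar z}^j\phi_i\qquad(1\leq i\leq p,\ j\geq1)
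\]
are algebraically independent over the algebra generated by all holomorphic and all antiholomorphic functions on the half-plane.
\end{cor}

\begin{proof}
Lift $\phi_i$ to $f_i\in\A$. We have $LR^{j+1}f_i=(s_i+j)(s_i-1-j)R^jf_i$, and likewise with $R$ and $L$ exchanged. So $f_i$ generates an irreducible module with basis $f_i$, $R^jf_i$, $L^jf_i$ ($j\geq1$), on which $R$ and $L$ are injective. The sum of these $p$ modules is direct, since it contains $p$ independent $K$-invariant vectors. It meets $\A_0$ trivially. By Theorem~\ref{main}, all these basis vectors are algebraically independent over the fraction field $\F_0$ of $\B$.

In Iwasawa coordinates $(z,\vartheta)$ we have
\[
R=e^{2i\vartheta}\Bigl(2iy\,\partial_z+\frac1{2i}\,\partial_\vartheta\Bigr),\qquad L=\overline R .
\]
Hence $\F_0$ contains the holomorphic and the antiholomorphic functions of $z$. It also contains $y$ and $e^{2i\vartheta}$, which are rational in the matrix entries. So the basis vectors and the functions in the statement are related by an invertible triangular substitution over $\F_0$.
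\end{proof}

\begin{rem}
The condition $s_i\notin\mathbb Z$ holds for all cusp forms, and it cannot be dropped. For an integer $s\geq2$, the operator $R^s$ sends the Eisenstein series $E(z,s)$ of $SL(2,\mathbb Z)$ to a holomorphic Eisenstein series of weight $2s$, which is differentially algebraic.
\end{rem}

\section{Products of Automorphic Forms}\label{sec:product}

We keep the setting of Theorem~\ref{main} and turn to Problem~\ref{prob:b}.

\begin{thm}\label{product}
Let $f_1$ and $f_2$ be non-constant automorphic forms.
\begin{enumerate}
\item If $f_1f_2$ is an automorphic form, then $f_1,f_2\in\A_0$. In particular this never happens when $\g'$ is not of Hermitian type.
\item Suppose that $G$ is simple of Hermitian type and that each $f_i$ generates an irreducible $(\g,K)$-module. Then $f_1f_2$ is an automorphic form if and only if $f_1$ and $f_2$ are both nearly holomorphic or both nearly antiholomorphic.
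\end{enumerate}
\end{thm}

\begin{proof}
(1) Choose a basis of a complement of $\A_0$ in $\A$. By Theorem~\ref{main} it generates a polynomial ring over $\B$. In this ring every automorphic form has degree at most one, and its linear part has coefficients in $\C$. The forms of degree zero are those in $\A_0$.

Suppose that $f_1f_2\in\A$ and $f_1\notin\A_0$. Then $f_1$ has degree one, so $f_2$ has degree zero. Comparison of linear parts shows that $f_2\in\C$, a contradiction. The same applies to $f_2$.

(2) If $f_1,f_2\in\A_+$, then $f_1f_2$ lies in $\OO_+$, and so $U(\kk_\C+\p_-)(f_1f_2)$ is finite-dimensional. The module generated by $f_1f_2$ therefore has a finite filtration by quotients of generalized Verma modules, and is $Z(\g_\C)$-finite. Hence $f_1f_2\in\A$. The case of $\A_-$ follows by conjugation.

Conversely, let $f_1f_2\in\A$. By (1) and Lemma~\ref{A0}~(3), each $f_i$ lies in $\A_+$ or in $\A_-$. We have to exclude the case $f_1\in\A_+$, $f_2\in\A_-$. Since $f_1f_2\in\B$, Theorem~\ref{main} shows that $f_1f_2\in\A_0$. Since $f_2$ is not constant, there is a largest $l\geq0$ with $R^lf_2\notin\A_+$. The forms $f_2,Rf_2,\dots,R^lf_2$ are linearly independent modulo $\A_+$. For large $j$ we have $R^j(f_1f_2)\in\OO_+$, and therefore
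\[
\sum_{i=0}^l\binom ji(R^{j-i}f_1)(R^if_2)\in\OO_+ .
\]
Proposition~\ref{key}~(1), applied to a basis of weight vectors, says that multiplication
\[
\OO_+\otimes_\C(\A/\A_+)\to\OO/\OO_+
\]
is injective. Hence $R^jf_1=0$. Then $f_1\in\A_+\cap\A_-=\C$, a contradiction.
\end{proof}

\begin{rem}
Irreducibility is needed in (2). If $f\in\A_+$, then $(f+\bar f)(f-\bar f)=f^2-\bar f^2$ is automorphic.
\end{rem}

\begin{cor}\label{triple}
Let $M$ be as in Corollary~\ref{laplace}, and let $\phi_0,\phi_1,\phi_2,\dots$ be any orthonormal eigenbasis of $L^2(M)$ with $\phi_0$ constant. If $P\in\C[x_1,\dots,x_p]$ has degree at least two, then
\[
\int_MP(\phi_1,\dots,\phi_p)\,\overline{\phi_l}\neq0\qquad\text{for infinitely many }l .
\]
In particular, for any $i,j\geq1$, infinitely many of the triple products $\int_M\phi_i\phi_j\overline{\phi_l}$ are non-zero.
\end{cor}

\begin{proof}
Otherwise $P(\phi_1,\dots,\phi_p)$ would equal a polynomial of degree at most one in finitely many of $\phi_1,\phi_2,\dots$. This contradicts Corollary~\ref{laplace}.
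\end{proof}

\end{document}
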